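\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pow}{\mathcal{P}}
\newcommand{\AD}{\textup{AD}}
\newcommand{\DC}{\textup{DC}}
\newcommand{\DCR}{\textup{DC}_{\R}}
\newcommand{\ADR}{\textup{AD}_{\R}}
\newcommand{\ZF}{\textup{ZF}}
\newcommand{\ZFC}{\textup{ZFC}}
\newcommand{\OR}{\textup{OR}}
\newcommand{\OD}{\textup{OD}}
\newcommand{\HOD}{\textup{HOD}}
\newcommand{\Col}{\textup{Col}}
\newcommand{\Env}{\textup{Env}}
\newcommand{\Deg}{\textup{Deg}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\res}{\mathord{\restriction}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fB}{\mathfrak{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainA}{Theorem \ref{redundant}}
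\newtheorem*{mainB}{Theorem \ref{lowerbound}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]
\renewcommand{\theclaim}{\arabic{claim}}

\begin{document}

\title[Determinacy and dependent choice beyond $K(\R)$]{Determinacy and dependent choice beyond $K(\R)$:\\ $\DCR$ is redundant in $\AD^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Woodin's axiom $\AD^+$ has three clauses: ordinal determinacy, the assertion that every set of reals is $\infty$-Borel, and dependent choice for the reals ($\DCR$). We prove in $\ZF$ that the first two clauses imply the third. We also prove that $\AD$ alone implies $\DCR$ unless there is an inner model of $\ADR$ containing all the reals. This strengthens Cunningham's theorem that $\AD+\lnot\DCR$ implies the existence of $\R^\dag$, and it extends the theorems of Kechris and Cunningham that $\AD$ implies $\DC$ in $L(\R)$ and in $K(\R)$.
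\end{abstract}

\maketitle

\section{Introduction}

In \cite{K84} Kechris reworked the construction of scales in $L(\R)$ so that it makes no use of dependent choice, and he deduced that $\AD$ implies $\DC$ in $L(\R)$. Cunningham \cite{Crcm} did the same for the real core model $K(\R)$. With the fine structure of real mice, whose basic acceptability theorem is proved in \cite{PartI}, he then obtained the following result (see \cite[4.23]{Cnot}).

\begin{theorem}[$\ZF+\AD$]\label{dagger}
If $\DCR$ fails, then $\R^\dag$ exists.
\end{theorem}

M\"uller \cite{Muller} extended Kechris's theorem to passive, countably iterable mice over their reals, assuming dependent choice for those reals in the background universe. Whether $\AD$ implies $\DCR$ is a well-known open problem (see \cite{Larson,MWc}). Each of the results above rests on a fine structural hierarchy over the reals, and this suggests:

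\begin{question}[Q]
Which determinacy hypotheses imply $\DCR$ when no such hierarchy is available?
\end{question}

The first hypothesis to consider is the one on which the general theory of determinacy models is built. A set of reals is \emph{$\infty$-Borel} if it is defined by an infinitary propositional formula lying in $L[S]$ for some set of ordinals $S$. \emph{Ordinal determinacy} asserts that for all $\lambda<\Theta$, all continuous $\pi\colon\lambda^\omega\to\R$ and all $A\subseteq\R$, the game on $\lambda$ with payoff $\pi^{-1}[A]$ is determined. Woodin's axiom $\AD^+$ consists of these two principles together with $\DCR$, which is either listed as a third clause or placed in the base theory (see \cite{Woodin,Larson}). We show that it can be omitted.

\begin{mainA}[$\ZF$]
Assume ordinal determinacy, and assume that every set of reals is $\infty$-Borel. Then $\DCR$ holds, and hence so does $\AD^+$.
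\end{mainA}

For $\AD$ alone, we raise the lower bound in Theorem \ref{dagger} from $\R^\dag$ to real determinacy.

\begin{mainB}[$\ZF+\AD$]
If $\DCR$ fails, then there is an inner model of $\ZF+\ADR$ containing all the reals.
\end{mainB}

The closest earlier result is Woodin's theorem that $\AD+\DCR+\lnot\AD^+$ yields an inner model of $\ADR$ (see \cite[\S9.1]{Woodin}). That theorem, like the rest of the theory of $\AD^+$, presupposes $\DCR$.

In place of real mice we use \emph{certified} sets. Roughly, a set is certified if a tree on the ordinals produces it once $\R$ has been collapsed, and if everything else that the tree produces over $\R$ also lies in $V$. The second requirement does the work that comparison does for mice. There are three main steps.
\begin{itemize}
\item If $B\subseteq\R$ is certified, then $L(B,\R)\models\DC$ (Theorem \ref{certDC}).
\item There are enough certified sets to make the Martin ultrapower well-founded over the envelope of a suitable tree (Lemma \ref{dominate}).
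\item So if $\DCR$ fails, then the projection of every such tree has a Suslin complement (Theorem \ref{complement}).
\end{itemize}

\begin{remark}
Several ideas are borrowed. Using the Martin ultrapower of a tree to generate its envelope is Woodin's idea; under $\DCR$ it appears in \cite{ST}. Without $\DCR$ this ultrapower may be ill-founded, and that is the difficulty we have to overcome. The chain condition argument in Lemma \ref{dominate} goes back to Vop\v{e}nka and Bukovsk\'y \cite{Buk}. The game in Theorem \ref{complement} is Wilson's form \cite{Wilson} of an argument of Martin and Woodin \cite{MW}. Lemma \ref{unions} adapts Woodin's method of strong $\infty$-Borel codes (see \cite{Larson}), and Lemma \ref{sigma21} is a uniform version of his theorem that $\Sigma^2_1$ sets are Suslin (see \cite{Steel}).
\end{remark}

Section \ref{models} collects some choiceless facts about the models $L(B,\R)$. Section \ref{certified} develops certified sets, and Section \ref{tame} contains the central argument. The two main theorems are proved in Sections \ref{secA} and \ref{secB}.

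\subsection{Preliminaries and notation}

We work in $\ZF+\AD$; note that ordinal determinacy implies $\AD$. We let $\R=\omega^\omega$ and identify $\R^n$ and $\R^\omega$ with $\R$. We write $\lnot B$ for $\R\setminus B$ and $\le_W$ for Wadge reducibility. $\DCR$ fails exactly when there is a \emph{bad relation}, that is, a $P\subseteq\R\times\R$ with $\forall x\exists y\,P(x,y)$ which admits no sequence $\langle x_n\rangle$ with $\forall n\,P(x_n,x_{n+1})$.

The following consequences of $\AD$ do not require $\DCR$, and we use them freely.
\begin{itemize}
\item Countable choice holds for sets of reals, and every well-orderable set of reals is countable.
\item (Wadge) For all $A,B\subseteq\R$, either $A\le_W B$ or $\lnot B\le_W A$.
\item (Coding lemma) If $\preceq$ is a prewellordering of length $\lambda$ and $\langle Z_\alpha:\alpha<\lambda\rangle$ are nonempty sets of reals, then $L(\preceq,\R)$ contains a sequence of nonempty sets $Z'_\alpha\subseteq Z_\alpha$. Every subset of $\lambda$ is coded by a $\boldsymbol{\Sigma}^1_1(\preceq,\prec)$ set.
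\item (Martin) The cone filter $\mu$ on the set $\Deg$ of Turing degrees is a countably complete ultrafilter. If a Turing cofinal set of reals is split into countably many pieces, then one piece contains the branches $[Q]$ of a pointed perfect tree $Q$.
\end{itemize}
A pointed perfect tree has branches of every degree above its own. We write $d(x)$ for the degree of $x$, and $\R_d$ for the set of reals recursive in $d$. ``Almost everywhere'' (a.e.) refers to $\mu$, and $[f]$ is the class of $f$ modulo $\mu$.

Trees are on $\omega\times\OR$ unless we say otherwise, and $T\res\alpha$ is the part of $T$ on $\omega\times\alpha$. A norm $\varphi$ is a \emph{Suslin norm} if the relations
\[x\le^*y\Leftrightarrow \varphi(x)<\infty\land\varphi(x)\le\varphi(y),\qquad x<^*y\Leftrightarrow\varphi(x)<\varphi(y)\]
are Suslin, where $\varphi=\infty$ off its domain. The prewellordering of the domain induced by $\varphi$ is $\le_\varphi$.

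\emph{Infinitary formulas} are built from the atoms ``$x(n)=m$'' by negation and set-sized disjunction. If $S$ is a set of ordinals and $\beta\in\OR$, then every set of the form $\{x:L[S,x]\models\psi(S,x,\beta)\}$ is defined by an infinitary formula in $L[S]$.

A \emph{closed game representation} of $B\subseteq\R$ assigns to each real $x$ a game $G_x$ of the following kind. In round $n$, player I plays a real $x_{2n}$ and an ordinal $\gamma_n$ below some fixed bound, and II plays a real $x_{2n+1}$. For every $n$, player I must meet a fixed condition on $(x\res n,x_0\res n,\dots,x_n\res n,\gamma_0,\dots,\gamma_n)$. We require that $x\in B$ if and only if I has a winning quasi-strategy in $G_x$. Kechris showed that such a representation gives a quasi-scale, and that a quasi-scale gives a uniformization \cite{K84}; both steps are recalled in \cite[\S2]{Muller}.

\begin{theorem}[$\ZF+\AD$; Kechris]\label{kechris}
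Every relation on $\R$ that has a closed game representation can be uniformized.
\end{theorem}

The next results will be applied only inside models of $\DC$. As usual, $S(\lambda)$ is the class of $\lambda$-Suslin sets, and $\lambda$ is a \emph{Suslin cardinal} if $S(\lambda)\ne\bigcup_{\alpha<\lambda}S(\alpha)$.

\begin{theorem}[$\ZF+\AD+\DC$]\label{quoted}\
\begin{enumerate}
\item[(a)] If $\lambda$ is a Suslin cardinal, then $S(\lambda)$ is not closed under complements. Hence it has a Wadge complete member.
\item[(b)] If $\lambda$ is the largest Suslin cardinal, then $\lambda$ is a regular limit cardinal, and $\Gamma=S(\lambda)$ has the scale property and is closed under real quantifiers and well-ordered unions. Every $\alpha<\lambda$ is the length of a prewellordering in $\Gamma\cap\check\Gamma$.
\item[(c)] If $V=L(E,\R)$, where $E$ and $\lnot E$ are Suslin, then the relation ``$y$ is ordinal definable from $E$ and $x$'' on the reals is Suslin.
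\item[(d)] If $B$ and $\lnot B$ are Suslin, then $B$ is the projection of a homogeneous tree on $\omega\times\lambda$ for some $\lambda<\Theta$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are due to Kechris \cite{K81}; see \cite[\S\S2--3]{Jackson}. Part (c) is the theorem of Martin and Steel \cite{MS83}, relativized to $E$. Part (d) is due to Martin; see \cite{MS08}.

\section{Inner models of $\DC$ above the reals}\label{models}

For $B\subseteq\R$ let $\Theta_B=\Theta^{L(B,\R)}$. In $L(B,\R)$ every set is ordinal definable from $B$ and a real. So in that model countable choice holds, $\Theta_B$ is regular, and $\DCR$ implies $\DC$. By the coding lemma, $L(B,\R)$ contains every bounded subset of $\Theta_B$. Note also that
\begin{equation}\label{lengths}
\text{if each $\alpha<\gamma$ is the length of a prewellordering $\le_WB$, then $\gamma<\Theta_B$.}
\end{equation}
If $B\notin L(B',\R)$, then every set of reals in $L(B',\R)$ is $\le_W B$, and so $\Theta_{B'}<\Theta_B$. Thus the models $L(B,\R)$ are well-ordered by inclusion, and each is determined by its $\Theta$.

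\begin{lemma}\label{bound}
For every $B$ there is an infinite $\delta_B<\Theta_B$ such that there is no $\delta_B$-sequence of distinct sets $\le_WB$.
\end{lemma}

\begin{proof}
Work in $L(B,\R)$. For each real $x$, the sets $\le_WB$ that are ordinal definable from $B$ and $x$ are canonically well-ordered, say in type $\eta_x$. Sending $x$ and a Wadge reduction to the position of the reduced set maps a subset of $\R^2$ onto $\eta=\sup_x\eta_x$. So $\delta_B=\eta^+<\Theta_B$. Every sequence is ordinal definable from $B$ and some $x$, so $\delta_B$ works in $L(B,\R)$. By the coding lemma, every $\delta_B$-sequence of sets $\le_WB$ in $V$ belongs to $L(B,\R)$.
\end{proof}

Let $T$ be a tree. For $x\in p[T]$ let $f_x$ be the leftmost branch of $T_x$, and for $s\in\omega^n$ let
\[T(s)=\{f_x\res n: s\subseteq x\in p[T]\}.\]
The pairs $(s,u)$ with $u\in T(s)$ form a subtree with the same projection. Hence every Suslin set is $\lambda$-Suslin for some $\lambda<\Theta$. Moreover, if each $T(s)$ has lexicographic order type at most $\delta\ge\omega$, then $p[T]$ is $\delta$-Suslin.

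\begin{lemma}\label{suslinbound}
If $\lambda$ is a Suslin cardinal and every $\lambda$-Suslin set is $\le_WB$, then $\lambda\le\delta_B$.
\end{lemma}

\begin{proof}
Let $T$ be a tree on $\omega\times\lambda$ and fix $s$. For $u\in T(s)$ let $A_u$ be the projection of the set of branches through $(s,u)$. If $f_x$ extends $u$ and $s\subseteq x$, then $x\in A_u$, but $x\notin A_v$ for any $v$ to the left of $u$. So the $\lambda$-Suslin sets $A_u$ are distinct, and $T(s)$ has order type less than $\delta_B$. Thus $p[T]$ is $\delta_B$-Suslin.
\end{proof}

Say that $w\colon\R\to\R$ \emph{dominates} $f\colon\Deg\to\omega_1$ if, for a cone of $x$, the real $w(x)$ codes a well-order of $\omega$ of length greater than $f(d(x))$.

\begin{lemma}\label{pointed}\
\begin{enumerate}
\item[(a)] Suppose that $L(B,\R)\models\DC$ and that some $w\in L(B,\R)$ dominates $f$. Then every function $g\le f$ agrees a.e.\ with a function in $L(B,\R)$. The classes below $[f]$ are well-ordered, in type less than $\Theta_B$.
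\item[(b)] Let $\preceq$ be a prewellordering of length $\alpha$, and let $f_\preceq(d)$ be the length of $\preceq$ on $\R_d$. Then some $w\in L(\preceq,\R)$ dominates $f_\preceq$, and $\alpha$ embeds into the classes below $[f_\preceq]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The integer of rank $g(d(x))$ in $w(x)$ takes a constant value $n$ on some pointed perfect tree $Q$. On a cone, $g$ is then definable from $w$, $Q$ and $n$. So the classes below $[f]$ are ordered in $V$ as they are in $L(B,\R)$. There they are well-ordered, by $\DC$, and they are a surjective image of $\R$.

(b) A real $x$ enumerates $\R_{d(x)}$, and this gives $w$. For the embedding, send $y$ to the class of the function giving the rank of $y$ in $\preceq$ on $\R_d$.
\end{proof}

\begin{definition}
Let $\cD=\{B\subseteq\R:L(B,\R)\models\DC\}$ and $\rho=\sup\{\Theta_B:B\in\cD\}$. Let $\Delta=\bigcup_{\lambda<\rho}S(\lambda)$.
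\end{definition}

Thus $A\in\Delta$ if and only if $A$ is Suslin in some $L(B,\R)$ satisfying $\DC$. In particular $\Delta\subseteq\cD$, and both classes are closed downward under $\le_W$. Each $B\in\cD$ has an ordinal \emph{Wadge rank}, computed in $L(B,\R)$; we give $B$ and $\lnot B$ the same rank.

If $P$ is a bad relation, then every member of $\cD$ is $\le_WP$. In that case $\rho<\Theta$ by (\ref{lengths}). Countable choice for reals then lets us make countably many choices from $\cD$ and, by the coding lemma, from $\pow(\rho)$.

\section{Certified sets}\label{certified}

In this section $\R$ always denotes the reals of $V$. A real \emph{codes} a set $X$ if it codes a relation isomorphic to membership on the transitive closure of $\{X\}$.

\begin{definition}
Let $U$ be a tree and let $V[G]$ be a set-generic extension.
\begin{enumerate}
\item $U$ \emph{produces} $X$ in $V[G]$ if some $z\in p[U]^{V[G]}$ codes $X$.
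\item $U$ \emph{accepts} $X$ in $V[G]$ if it produces the pair $(\R,X)$ there.
\item $U$ is a \emph{certificate} if every set that it accepts, in any set-generic extension, belongs to $V$.
\item $X$ is \emph{certified} by $U$ if $U$ is a certificate which accepts $X$ in some set-generic extension.
\end{enumerate}
\end{definition}

Given a code $z_0$, the existence of an isomorphic $z\in p[U]$ is the ill-foundedness of a tree in $L[U,z_0]$. By passing to a product extension, we see that if $U$ produces $X\in V$ in one extension, then it does so in every extension in which $X$ has a code.

We shall describe trees by describing their projections. We start from projections of given trees, Borel conditions, and the condition that a relation on $\omega$ maps order-preservingly into a given ordinal. We combine these by countable conjunctions, countable disjunctions and existential real quantifiers. Every such description yields a canonical tree, which has the described projection in all generic extensions.

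\subsection{Certified sets satisfy dependent choice}

\begin{lemma}\label{basic}\
\begin{enumerate}
\item[(a)] If $U$ certifies $X$, then every element of $L(X,\R)$ is certified by a tree which is ordinal definable from $U$.
\item[(b)] If $B$ and $\lnot B$ are Suslin, then $B$ is certified.
\item[(c)] If $\varphi$ is a Suslin norm, then $\le_\varphi$ is certified by a tree which is definable from trees for $\le^*$ and $<^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix a limit ordinal $\xi$. Let $U'$ produce $(\sigma,Y)$ when there are $X'$ and a limit level $L_{\xi'}(X',\sigma)$ of height at most $\xi$ such that $Y\in L_{\xi'}(X',\sigma)$ and $U$ produces $(\sigma,X')$. If $\sigma=\R$, then $X'\in V$, and so $Y\in V$. Each element of $L(X,\R)$ is accepted when $\xi$ is large.

(b) Let $B=p[T_0]$ and $\lnot B=p[T_1]$. Produce $(\sigma,B')$ when $B'\subseteq\sigma\cap p[T_0]$ and $\sigma\setminus B'\subseteq p[T_1]$. The only accepted set is $B$.

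(c) Produce $(\sigma,\preceq)$ when $\preceq$ is a relation with field $F\subseteq\sigma$ and, for all $x\in F$ and $y\in\sigma$,
\[(y\preceq x\land y\le^*x)\ \lor\ (y\not\preceq x\land x<^*y).\]
Here $\le^*$ and $<^*$ are interpreted by the trees. If $\sigma=\R$, then $F=\{x:\varphi(x)<\alpha\}$ for some $\alpha$, and $\preceq$ is the restriction of $\le_\varphi$ to $F$.
\end{proof}

\begin{theorem}\label{certDC}
Every certified set of reals belongs to $\cD$.
\end{theorem}

\begin{proof}
By Lemma \ref{basic}(a), it is enough to show that no bad relation is certified. Suppose that $U$ certifies a bad relation $P$, regarded as a subset of $\R$.

Code a list $x_0,x_1,\dots$ of reals by a real $z$, so that $z\res n$ depends only on the $x_i\res n$ with $i<n$. For such a list and for $b\in2^\omega$, put $\sigma=\{x_i:i\in\omega\}$ and $P'=\{x_i:b(i)=1\}$. Let $U'$ be a tree projecting to the pairs $(z,b)$ such that
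\begin{itemize}
\item $x_i=x_j$ implies $b(i)=b(j)$,
\item $P'$ is total on $\sigma$, and no element of $\sigma$ codes an infinite $P'$-chain, and
\item $U$ produces $(\sigma,P')$.
\end{itemize}
Consider the following closed game. In round $n$, player I appends a nonempty finite sequence of reals to a list, and plays a bit $b(n)$ and an ordinal $\gamma(n)$. Then II appends one real to the list. Player I must keep $(z\res n,b\res n,\gamma\res n)$ in $U'$ for every $n$.

Player I has a winning quasi-strategy. Indeed, force with $\R^{<\omega}$ to list $\R$. In the extension, $P$ determines $b$, and there is a leftmost $\gamma$ with $(z,b,\gamma)\in[U']$. In round $n$, player I may extend the list to any condition deciding $b(n)$ and $\gamma(n)$, and play the decided values.

Let $\cW$ be the largest winning quasi-strategy for I, and force with the positions in $\cW$. Since II may play any real, a generic run lists $\R$. The resulting set $P'$ is accepted by $U$, so it lies in $V$. Hence some $u\in\cW$, with II to move, forces $P'=P_0$ for a fixed $P_0\in V$. By the definition of $U'$, the relation $P_0$ is bad.

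Let $m$ be the length of the list in $u$. Let $G_x$ be the continuation of the game from the position $u^\frown x$, with the additional rule $b(m)=1$. If $x\in P_0$, then no extension of $u^\frown x$ in $\cW$ sets $b(m)=0$, so $\cW$ wins $G_x$ for I. Conversely, suppose that I has a winning quasi-strategy in $G_x$. Its positions lie in $\cW$, and one of them sets $b(m)=1$. That position forces $x\in P'$, so $x\in P_0$.

Code each move of I by one real and one ordinal. Every violation of the rules is then visible from finitely many ordinals and finite initial segments of the reals. So $x\mapsto G_x$ is a closed game representation of $P_0$. By Theorem \ref{kechris}, $P_0$ has a uniformizing function. Iterating this function gives an infinite $P_0$-chain, a contradiction.
\end{proof}

\begin{corollary}\label{cofomega}
Assume that $\DCR$ fails and that $\cf(\rho)=\omega$. Then $S(\rho)\subseteq\Delta$.
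\end{corollary}

\begin{proof}
Otherwise $\rho$ is a Suslin cardinal. If $B\in\cD$, then by Lemma \ref{suslinbound} some $\rho$-Suslin set is not $\le_W\lnot B$, and so $B$ is $\rho$-Suslin. Choose prewellorderings $\preceq_n\in\cD$ whose lengths are cofinal in $\rho$, together with trees for them and for their complements. Their join $B$ is Suslin and co-Suslin, so $B\in\cD$. But $\Theta_B>\rho$.
\end{proof}

\subsection{Two closure properties}

\begin{lemma}\label{allcert}
Fix a set $p$. Let $\cC$ be the collection of all sets of reals certified by trees that are ordinal definable from $p$. Then $\cC$ is itself certified by such a tree.
\end{lemma}

\begin{proof}
The certificates that are ordinal definable from $p$ are canonically well-ordered, and a disjoint union of certificates is a certificate. So a single such tree $U$ certifies every member of $\cC$. Let $U'$ produce $(\sigma,\cC')$ when $\cC'\subseteq\pow(\sigma)$, the tree $U$ produces $(\sigma,B)$ for each $B\in\cC'$, and $\cC'$ is closed under complements and under preimages by continuous functions coded in $\sigma$. Then $U'$ accepts $\cC$.

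Suppose that $U'$ accepts $\cC'$. Each member of $\cC'$ is certified by $U$, so $\cC'\subseteq\cC\subseteq\cD$. By Wadge's lemma, $\cC'$ consists of the members of $\cC$ of Wadge rank less than some ordinal. Hence $\cC'\in V$.
\end{proof}

\begin{definition}
A tree $K$ is \emph{thin} if every $z\in p[K]$ codes a pair $(Y,Z)$ with $Y\subseteq\OR$ and $Z\subseteq\sup Y$, and for each $Y$ only countably many $Z$ occur.
\end{definition}

\begin{lemma}\label{thin}
Suppose that a thin tree $K$ produces $(Y,Z)$ in $V[G]$, where $Y\in V$ is an infinite set of ordinals and $Z\subseteq\sup Y$. Then $Z\in V$.
\end{lemma}

\begin{proof}
Let $K'$ project to the pairs $(y,b)$ with the following property. There are $z\in p[K]$ and a bijection from $\omega$ onto the supremum of the first set coded by $z$, such that $y$ is the induced copy of the ordering together with the first set, and $b$ is the induced copy of the second set. Well-orders are rigid, so in $V$ every section $p[K']_y$ is countable.

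By the Mansfield--Solovay theorem, in any generic extension and for any $y$, either $p[K']_y\subseteq L[K',y]$, or $2^{<\omega}$ embeds into $K'_y$ with splitting in the coordinate $b$. The existence of such a $y$ and such an embedding is the ill-foundedness of a tree on the ordinals in $V$. It would therefore give an uncountable section in $V$. So the first alternative always holds.

Now let $e\colon\omega\to\sup Y$ be a bijection that is generic over $V[G]$ for the forcing by finite conditions. The copy $y$ induced by $e$ lies in $V[e]$, and so $e^{-1}[Z]\in V[e]$. Hence $Z\in V[G]\cap V[e]=V$.
\end{proof}

\section{Tame trees}\label{tame}

\begin{definition}
A tree $T$ on $\omega\times\kappa$ is \emph{tame} if
\begin{enumerate}
\item[(T1)] $\cf(\kappa)>\omega$,
\item[(T2)] $T\in L(\le_\varphi,\R)$ for some Suslin norm $\varphi$, and
\item[(T3)] there is a thin tree $K$ such that $p[K]$ contains a code for $(Y,Z)$ whenever $Y$ is a bounded subset of $\omega_1$, $Z\subseteq\sup Y$, and $Z\in L[T\res\alpha,Y]$ for some $\alpha<\kappa$.
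\end{enumerate}
\end{definition}

\subsection{The Martin ultrapower below a tame tree}

The next lemma is the heart of the paper. If the certified sets did not reach as far as $h$, they would determine a cut in the Martin ultrapower. We shall find a well-founded elementary submodel of an ultraproduct in which this cut is an ordinal, and use that submodel to certify a new set.

\begin{lemma}\label{dominate}
Let $T$ be a tame tree on $\omega\times\kappa$. Suppose that $h\colon\Deg\to\omega_1$ satisfies
\[h(d(x))<\sup_{\alpha<\kappa}\omega_1^{L[T\res\alpha,x]}\]
for a cone of $x$. Then for some $B\in\cD$, a function in $L(B,\R)$ dominates $h$.
\end{lemma}

\begin{proof}
Fix $\varphi$ and $K$ as in (T2) and (T3). Let $S$ be a set of ordinals coding $T$, $K$ and trees for $\le^*$ and $<^*$. Let $A\subseteq\R$ code $h$. The hypotheses hold in $L(A,S,\R)$ and the conclusion is absolute, so we may assume that $V=L(A,S,\R)$. In this proof ``$\OD$'' means ordinal definable from $A$ and $S$. Every set is $\OD$ from a real, so countable choice holds.

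Let $\cC$ be the collection of sets of reals certified by $\OD$ trees. Let $N=L(\cC,\R)$ and $\theta=\Theta^N$. By Lemmas \ref{basic} and \ref{allcert} and Theorem \ref{certDC},
\[\pow(\R)\cap N=\cC\subseteq\cD\quad\text{and}\quad T\in N.\]
Let $\cF$ be the set of functions $f\colon\Deg\to\omega_1$ dominated by a function in $N$. By Lemma \ref{pointed}, the classes $[f]$ for $f\in\cF$ form an initial segment of the Martin ultrapower of order type $\theta$, and each has a representative in $N$. We identify these classes with the ordinals below $\theta$.

It suffices to prove that $h\in\cF$. Suppose not. Then $f<h$ a.e.\ for every $f\in\cF$.

\begin{claim}\label{surj}
$N$ contains a sequence $\langle\pi_\alpha:\alpha<\theta\rangle$ such that $\pi_\alpha$ maps a subset of $\R$ onto $\alpha$.
\end{claim}

\begin{proof}[Proof of Claim \ref{surj}]
Let $f\in N$ represent $\alpha$. For a cone of $x$, let $w_f(x)$ be the least well-order of a subset of $\omega$ in $L[T,x]$ of type $f(d(x))$. For a pointed perfect tree $Q$, put $\pi_\alpha(Q,n)=\beta$ if $\beta$ has a representative $g\in N$ such that $n$ has rank $g(d(x))$ in $w_f(x)$ for all $x\in[Q]$ of sufficiently high degree. This does not depend on the choice of $f$. The map is onto, as in the proof of Lemma \ref{pointed}.
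\end{proof}

For each degree $d$, let $H_d$ be $\HOD_{T,d}$ as computed in $L(T,\R)$. Here $d$ is a single parameter, and its members are not allowed as parameters. The ordinal $\omega_1$ is inaccessible in $H_d$. Let $e_d\colon\omega_1\to V_{\omega_1}^{H_d}$ enumerate $V_{\omega_1}^{H_d}$, first by rank and then by the canonical well-order. Call an infinitary formula \emph{$d$-null} if no real of degree $d$ satisfies it. Using G\"odel pairing, let $Y_d\subseteq\omega_1$ code the relation $e_d(\alpha)\in e_d(\beta)$ together with the set of $\alpha$ for which $e_d(\alpha)$ is a $d$-null formula. Then $Y_d\in H_d$, and the functions $d\mapsto e_d$ and $d\mapsto Y_d$ lie in $N$.

Call $\eta>\omega$ \emph{$d$-good} if $e_d[\eta]=V_\eta^{H_d}$. These ordinals form a club in $\omega_1$. If $\eta$ is $d$-good, then $Y_d\cap\eta$ is unbounded in $\eta$, and it codes $V_\eta^{H_d}$ together with its $d$-null formulas.

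\begin{claim}\label{good}
If $f\in\cF$ and $f^+(d)$ is the least $d$-good ordinal above $f(d)$, then $f^+\in\cF$.
\end{claim}

\begin{proof}[Proof of Claim \ref{good}]
We may assume that $T$, $f$ and a function dominating $f$ all lie in $L(B,\R)$, where $B\in\cC$. Work in this model, which satisfies $\DC$. The ultraproduct $(H,\in,e)$ of the structures $(V_{\omega_1}^{H_d},\in,e_d)$ is well-founded, and $[f]<\Theta_B\le\OR^H$.

By the coding lemma and Lemma \ref{bound}, a well-orderable family of subsets of an ordinal below $\Theta_B$ has size less than $\Theta_B$. Since $\Theta_B$ is regular, it follows by induction on $\alpha<\Theta_B$ that $e$ enumerates $V_\alpha^H$ in fewer than $\Theta_B$ steps. Closing off in $\omega$ steps gives $[f^+]<\Theta_B$. Let $\preceq$ be a prewellordering longer than $[f^+]$. By Lemma \ref{pointed}(b), $f^+<f_\preceq$ a.e., and so $f^+\in\cF$.
\end{proof}

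Let $\eta$ be $d$-good. An \emph{obstruction} at $\eta$ is an unbounded set $Z\subseteq\eta$ such that either
\begin{enumerate}
\item[(i)] $Z$ has order type less than $\eta$, or
\item[(ii)] the $e_d(\xi)$ for $\xi\in Z$ are formulas which are not $d$-null, but whose pairwise conjunctions are $d$-null.
\end{enumerate}

\begin{claim}\label{obstruction}
For almost every $d$ and every $d$-good $\eta\le h(d)$, there is an obstruction $Z$ at $\eta$ such that $Z\in L[T\res\alpha,Y_d\cap\eta]$ for some $\alpha<\kappa$.
\end{claim}

\begin{proof}[Proof of Claim \ref{obstruction}]
Let $x$ have degree $d$, and choose $\alpha$ so that $\eta$ is countable in $L[T\res\alpha,x]$. Put $M=L[T\res\alpha,Y_d\cap\eta]$. Then $M\subseteq H_d$ and $V_\eta^M=V_\eta^{H_d}$. Let $\mathbb{P}\in M$ consist of the formulas in $V_\eta^M$ that are not $d$-null, with $\psi\le\psi'$ when $\psi\land\lnot\psi'$ is $d$-null.

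Suppose that $M$ contains no obstruction at $\eta$. Then $\eta$ is regular in $M$, and every antichain of $\mathbb{P}$ in $M$ belongs to $V_\eta^M$. If $\Phi\in M$ is a maximal antichain, then $\lnot\bigvee\Phi$ is in $V_\eta^M$ and must be $d$-null. So $x$ satisfies a member of $\Phi$. Hence the set $G$ of conditions satisfied by $x$ is a generic filter over $M$. Since $\mathbb{P}$ is $\eta$-c.c.\ in $M$, the ordinal $\eta$ is uncountable in $M[G]$. But $L[T\res\alpha,x]\subseteq M[G]$, a contradiction.
\end{proof}

Fix a large $\chi$ by reflection, and let $\mathfrak{M}_d$ be $V_\chi\cap L[S,Y_d]$, with its canonical well-order and with constants for $S$ and $Y_d$. \L o\'s's theorem holds for the ultraproduct $\prod_d\mathfrak{M}_d/\mu$, although we do not know that this ultraproduct is well-founded. Let $\mathfrak{H}$ consist of those of its elements (equivalence classes) that are $\OD$.

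Least witnesses are $\OD$, so $\mathfrak{H}$ is an elementary submodel. It has no infinite descending sequence, because we could choose representatives and apply the countable completeness of $\mu$. It is also well-orderable. Therefore $\mathfrak{H}$ is well-founded.

Every class in the initial segment $\theta$ is $\OD$, being determined by its position, and $[h]$ is $\OD$. Let $[g]$ be the least ordinal of $\mathfrak{H}$ outside this initial segment. Then $g\le h$ a.e., and $[g]$ collapses to $\theta$. By Claim \ref{good}, $\mathfrak{H}$ satisfies that $[g]$ is a limit of good ordinals. So $g(d)$ is $d$-good a.e.

By Claim \ref{obstruction}, (T3) and absoluteness, almost every $\mathfrak{M}_d$ satisfies: there is an obstruction $Z$ at $g(d)$ such that $\Col(\omega,g(d))$ forces that $K$ produces $(Y_d\cap g(d),Z)$. Let $[d\mapsto Z_d]\in\mathfrak{H}$ be a witness. Let $Z$, $Y$ and $K^*$ be the images under the transitive collapse of $\mathfrak{H}$ of
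\[[d\mapsto Z_d],\qquad[d\mapsto Y_d\cap g(d)],\qquad[d\mapsto K].\]
We make three observations.
\begin{enumerate}
\item $Y$ and $Z$ are unbounded subsets of $\theta$, and $K^*$ produces $(Y,Z)$ after forcing with $\Col(\omega,\theta)$.
\item $K^*$ is $\OD$. It is thin, because $p[K^*]\subseteq p[K]$ in $V$ by countable completeness.
\item $Y\in N$, because $Y=\{[f]:f\in\cF\cap N\text{ and }f(d)\in Y_d\text{ a.e.}\}$.
\end{enumerate}
By (3), some $\OD$ tree $U$ certifies $(\cC,Y)$. Let $U'$ produce $(\sigma,(\cC',Z'))$ when there is an infinite $Y'\subseteq\theta$ with $Z'\subseteq\sup Y'$ such that $U$ produces $(\sigma,(\cC',Y'))$ and $K^*$ produces $(Y',Z')$. By (2) and Lemma \ref{thin}, $U'$ is an $\OD$ certificate. By (1), it certifies $(\cC,Z)$. Put $N'=L(\cC,Z,\R)$. Lemma \ref{basic}(a) gives $\pow(\R)\cap N'=\cC$, and so $\Theta^{N'}=\theta$.

\begin{claim}\label{cofinal}
$N'$ contains a map from a subset of $\R$ onto $Z$.
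\end{claim}

\begin{proof}[Proof of Claim \ref{cofinal}]
This is clear if $Z$ has order type less than $\theta$. Otherwise almost every $Z_d$ satisfies (ii). Let $\xi\in Z$ be represented by $f\in N$, so that $f(d)\in Z_d$ a.e. The set
\[X_f=\{x: x\text{ satisfies the formula }e_{d(x)}(f(d(x)))\}\]
meets almost every degree, so it contains $[Q]$ for a pointed perfect tree $Q$. If $f'$ represents a different element of $Z$, then $X_f\cap X_{f'}$ is disjoint from a cone. So $Q$ determines $\xi$, and the map $Q\mapsto\xi$ is as required.
\end{proof}

Since $Z$ is unbounded in $\theta$, Claims \ref{surj} and \ref{cofinal} give a map in $N'$ from $\R$ onto $\theta=\Theta^{N'}$. This contradiction proves the lemma.
\end{proof}

\subsection{The complement of a tame tree}

\begin{theorem}\label{complement}
Assume that $\DCR$ fails. If $T$ is tame, then $\lnot p[T]\in\Delta$.
\end{theorem}

\begin{proof}
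Let $T$ be on $\omega\times\kappa$, let $A=\lnot p[T]$, and let $P$ be a bad relation. We may assume that $A\neq\emptyset$. The \emph{envelope} $\Env$ consists of those $B\subseteq\R$ such that, for a cone of $x$, the set of indices of $x$-recursive reals in $B$ belongs to $\bigcup_{\alpha<\kappa}L[T\res\alpha,x]$. It is closed under complements and downward under $\le_W$.

\begin{claim}\label{wf}
If ${\prec}\in\Env$ has no infinite descending sequence, then it is well-founded, with rank less than $\rho$.
\end{claim}

\begin{proof}[Proof of Claim \ref{wf}]
The restriction of $\prec$ to the countable set $\R_d$ is well-founded. Let $h(d)$ be its height and let $r_y(d)$ be the rank of $y$ in it. Then $y\mapsto[r_y]$ maps $\prec$ order-preservingly below $[h]$. Lemma \ref{dominate} applies to $h$, so the claim follows from Lemma \ref{pointed}(a).
\end{proof}

In particular $P\notin\Env$, and so every member of $\Env$ is $\le_WP$. Let $\cN$ be the set of norms from $A$ onto an ordinal that are ordinal definable from $T$ and $P$ and whose strict orderings lie in $\Env$. Let $\cN_d$ consist of the members of $\cN$ whose strict orderings reduce to $P$ by a function coded in $\R_d$. Each $\cN_d$ is countable, and each member of $\cN$ lies in almost every $\cN_d$.

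\begin{claim}\label{semi}
Some $\cN_d$ is a semiscale on $A$.
\end{claim}

\begin{proof}[Proof of Claim \ref{semi}]
Suppose not. Consider the following game $G_d$. In round $n$, player I plays $x(n)\in\omega$ and $f(n)<\kappa$, then II plays $\varphi_n\in\cN_d$, and then I plays an ordinal $\beta_n$. Player I must ensure that $(x\res(n+1),f\res(n+1))\in T$, and that some $y\in A$ extending $x\res(n+1)$ has $\varphi_i(y)=\beta_i$ for all $i\le n$.

There is a sequence in $A$ which converges to some $x\in p[T]$ and on which every norm in $\cN_d$ is eventually constant. Player I wins by playing $x$, a branch of $T_x$, and the eventual values. The game is closed and its moves are well-ordered, so I has a canonical winning strategy $F_d$. By (T1), there is a least $\alpha_d<\kappa$ above all the values $f(n)$ that $F_d$ ever plays.

We define a single play $\varphi_0,\varphi_1,\dots$ for II. Suppose that $\varphi_i\in\cN$ is defined for $i<n$. For almost every $d$, the strategy $F_d$ answers these moves with sequences $x\res(n+1)$ and $f_d\res(n+1)$. By countable completeness, the first does not depend on $d$. For $y\in A$, let $r_{n,y}(d)$ be the rank of $f_d\res(n+1)$ in the well-founded tree $(T\res\alpha_d)_y$, or $0$ if it is not a node. Put $y\prec_ny'$ if $[r_{n,y}]<[r_{n,y'}]$.

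This relation has no infinite descending sequence. On any countable set of reals it agrees with the comparison of the ranks $r_{n,y}(d)$ for one fixed $d$. On such a set, $A$ agrees with $\lnot p[T\res\alpha]$ for all large $\alpha<\kappa$. Hence ${\prec_n}\in\Env$. By Claim \ref{wf}, its rank function is a norm $\varphi_n\in\cN$.

Now fix a degree $d_0$ lying in all of the countably many cones used above, and let $\beta_n$ be the ordinals played by $F_{d_0}$. Choose $y_n\in A$ extending $x\res(n+2)$ with $\varphi_n(y_n)=\beta_n$ and $\varphi_{n+1}(y_n)=\beta_{n+1}$. For almost every $d$, the sequence $f_d\res(n+2)$ is a node of $(T\res\alpha_d)_{y_n}$. Also $\varphi_{n+1}(y_{n+1})=\varphi_{n+1}(y_n)$. Therefore
\[[r_{n+1,y_{n+1}}]=[r_{n+1,y_n}]<[r_{n,y_n}]\]
for all $n$. This contradicts countable completeness.
\end{proof}

The tree of this semiscale projects to $A$, by countable choice for reals. By Claim \ref{wf}, each of its norms has length less than $\rho$. If these lengths are bounded below $\rho$, then $A\in\Delta$. If not, then $\cf(\rho)=\omega$ and Corollary \ref{cofomega} applies.
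\end{proof}

\subsection{The pointclass $\Delta$ when $\DCR$ fails}

Throughout this subsection we assume that $\DCR$ fails.

\begin{lemma}\label{selfdual}
$\Delta$ is closed under complements. Hence $p[T]\in\Delta$ for every tame tree $T$.
\end{lemma}

\begin{proof}
Suppose that $A\in\Delta$ and $\lnot A\notin\Delta$. Choose $B\in\cD$ such that $A$ is Suslin in $L(B,\R)$, and work in that model. There $\lnot A$ is not Suslin, so every Suslin set is $\le_WA$. Thus there is a largest Suslin cardinal $\lambda$, and Theorem \ref{quoted}(b) applies to $\Gamma=S(\lambda)$. Let $T$ be a tree on $\omega\times\lambda$ with $p[T]=A$. We check that $T$ is tame in $V$.

(T1) holds because $\lambda$ is regular in $L(B,\R)$, which contains $\pow(\lambda)$. For (T2), a $\Gamma$-norm $\varphi$ on $A$ is a Suslin norm. Lemma \ref{suslinbound} gives $\lambda<\Theta_A$, and so $T\in L(\le_\varphi,\R)$.

For (T3), let $\mathcal{K}$ be the set of all codes for the pairs $(Y,Z)$ described there. For each $Y$ the corresponding sets $Z$ form a well-orderable, and hence countable, family. If $Z\in L[T\res\alpha,Y]$, then $Z\in L_\beta[T\res\alpha,Y]$ for some $\beta<\lambda$, by condensation. For fixed $\alpha$ and $\beta$, the coding lemma shows that the latter condition is projective in any prewellordering of length $\max(\alpha,\beta,\omega_1)$. So it is in $\Gamma$. Thus $\mathcal{K}$ is a well-ordered union of sets in $\Gamma$, and so $\mathcal{K}$ is Suslin.

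Theorem \ref{complement} now gives $\lnot A\in\Delta$, a contradiction. The second assertion follows from the first and Theorem \ref{complement}.
\end{proof}

\begin{lemma}\label{joins}
For every countable $\mathcal{A}\subseteq\Delta$ there is an $E\in\Delta$ such that every member of $\mathcal{A}$ is $\le_WE$, and $E$ and $\lnot E$ are Suslin in $L(E,\R)$.
\end{lemma}

\begin{proof}
If $\lambda<\rho$ is a Suslin cardinal, then $S(\lambda)$ is computed correctly in a model of $\DC$, so it has a complete set. By Lemma \ref{selfdual}, there is a least Suslin cardinal $\lambda'<\rho$ such that the complements of $\lambda$-Suslin sets are $\lambda'$-Suslin. Let $\Lambda$ be a countable set of Suslin cardinals below $\rho$, closed under $\lambda\mapsto\lambda'$, with $\mathcal{A}\subseteq\bigcup_{\lambda\in\Lambda}S(\lambda)$.

For each $\lambda\in\Lambda$ choose a complete set for $S(\lambda)$, and trees for it and its complement. Let $E$ be the join of these sets. Then $E$ and $\lnot E$ are $(\sup\Lambda)$-Suslin, so $E\in\cD$ by Lemma \ref{basic}(b) and Theorem \ref{certDC}. By Lemma \ref{suslinbound}, $\sup\Lambda\le\delta_E<\Theta_E$. So $E$ is as required.
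\end{proof}

From now on, $\kappa$ denotes $\sup\{\Theta_B:B\in\Delta\}$. It is a cardinal, and $\kappa\le\rho<\Theta$.

\begin{theorem}\label{structure}
Assume that $\DCR$ fails.
\begin{enumerate}
\item[(a)] If $B\in\Delta$, then $\pow(\R)\cap L(B,\R)\subseteq\Delta$, and there is a Suslin cardinal $\lambda$ with $\Theta_B\le\lambda<\kappa$.
\item[(b)] Every set in $\Delta$ is Suslin in $L(B,\R)$ for some $B\in\Delta$. Every relation in $\Delta$ can be uniformized in $\Delta$.
\item[(c)] $\cf(\kappa)>\omega$.
\item[(d)] If $B\notin\Delta$, then $\kappa<\Theta_B$.
\item[(e)] If $B$ and $\lnot B$ are $\kappa$-Suslin, then $B\in\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Take $E\ge_WB$ as in Lemma \ref{joins}. Let $R(x,y)$ hold when $y$ is not ordinal definable from $E$ and $x$ in $L(E,\R)$. By Theorem \ref{quoted}(c) and Lemma \ref{selfdual}, $R\in\Delta$. The relation $R$ is total and has no uniformization in $L(E,\R)$. So the least $\lambda$ with $R\in S(\lambda)$ is at least $\Theta_E$. Let $A\in\Delta$ be complete for $S(\lambda)$. Then $\lambda<\Theta_A\le\kappa$ by Lemma \ref{suslinbound}. Hence $A\notin L(E,\R)$, and every set of reals in $L(E,\R)$ is $\le_WA$.

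(b) This follows from Lemma \ref{joins} and (a).

(c), (d) By (a), every ordinal below $\kappa$ is the length of a prewellordering in $\Delta$. Countably many of these reduce to a single $E\in\Delta$, and all of them reduce to any $B\notin\Delta$. Now apply (\ref{lengths}).

(e) We have $B\in\cD$. If $B\notin\Delta$, then $\kappa<\Theta_B\le\rho$ by (d), and so $B\in\Delta$ after all.
\end{proof}

\section{Dependent choice is redundant in $\AD^+$}\label{secA}

Each set in $\Delta$ has a tree, but we cannot yet choose trees for uncountably many such sets at once. Ordinal determinacy supplies a substitute for this choice.

\begin{lemma}\label{unions}
Assume ordinal determinacy, and assume that $\DCR$ fails. Let $\langle S_\alpha,A_\alpha:\alpha<\kappa\rangle$ be such that each $S_\alpha$ is a bounded subset of $\kappa$, and $A_\alpha\subseteq\R$ is defined by an infinitary formula in $L[S_\alpha]$. Then $A=\bigcup_{\alpha<\kappa}A_\alpha$ is $\kappa$-Suslin.
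\end{lemma}

\begin{proof}
We may assume that every $A_\alpha$ is nonempty. Consider structures $c=(X,\le,D,\langle b_s:s\in\omega^{<\omega}\rangle)$, where $X$ is a nonempty set of ordinals, $\le$ is a preorder on $X$, $D\subseteq X\times X$, and $b_s\subseteq X$. Let $A(c)$ be the set of reals $x$ for which some downward directed $G\subseteq X$ meets every section $D_\xi$ ($\xi\in X$) and every $b_{x\res n}$. For countable $c$, this is an analytic condition on $x$ and a code for $c$.

Fix $\alpha$, and let $d$ be a degree with $A_\alpha\cap\R_d\ne\emptyset$. Work in $L(S_\alpha,\R)$. The nonempty subsets of $A_\alpha\cap\R_d$ that are ordinal definable from $S_\alpha$ and $d$ form a Vop\v{e}nka forcing, which has a canonical copy in $\HOD_{S_\alpha,d}$. The forcing is countable, and so is the family of its dense sets in $\HOD_{S_\alpha,d}$. Let $c_d$ be the canonical structure on a countable ordinal $\eta_d$ that lists these conditions and dense sets, with repetitions if necessary. Here $b_s$ consists of the conditions all of whose members extend $s$. Then
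\begin{equation}\label{sandwich}
A_\alpha\cap\R_d\subseteq A(c_d)\subseteq A_\alpha.
\end{equation}
For the first inclusion, let $G_{x,d}$ be the set of conditions containing $x$. It meets each of the dense sets, since the union of such a set is all of $A_\alpha\cap\R_d$. For the second, let $G$ witness $x\in A(c_d)$, so that $G$ generates a generic filter over $\HOD_{S_\alpha,d}$. By induction on the subformulas $\psi$ of the formula defining $A_\alpha$, the real $x$ satisfies $\psi$ if and only if some condition in $G$ consists of reals satisfying $\psi$.

By Theorem \ref{structure}(a) and (b), a function in $\Delta$ dominates $d\mapsto\eta_d$. So by Lemma \ref{pointed}(a), the ultraproduct $c^\alpha=\prod_dc_d/\mu$ is a structure on an ordinal $\lambda_\alpha<\kappa$, and it is computed correctly in $L(E,\R)$ for all sufficiently large $E\in\Delta$. No choices were made, so the sequence $\langle c^\alpha:\alpha<\kappa\rangle$ exists.

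Consider the following game on $\kappa$. Player I plays $\alpha$, and then II and I alternately play ordinals $\xi_n$. A move $\xi_n\ge\lambda_\alpha$ is read as $0$. Let $X=\{\xi_n:n\in\omega\}$. Player II wins if $A(c^\alpha\res X)\subseteq A$. The outcome depends only on the atomic diagram of $\langle\xi_n:n\in\omega\rangle$ in $c^\alpha$, which is a continuous function of the run. So the game is determined.

\begin{claim}\label{notI}
Player I has no winning strategy.
\end{claim}

\begin{proof}[Proof of Claim \ref{notI}]
Fix a strategy for I, with first move $\alpha$, and write $c=c^\alpha$ and $\lambda=\lambda_\alpha$. Its later responses are given by a function $\Sigma\colon\lambda^{<\omega}\to\lambda$. Work in a model $L(E,\R)$, with $E\in\Delta$, that contains $\Sigma$ and computes $c$. It satisfies $\DC$, so the ultraproduct
\[M=\prod\nolimits_dL[\Sigma,c,c_d]/\mu=L[j(\Sigma),j(c),c]\]
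is well-founded, where $j$ is given by the constant functions.

The map $j\res\lambda$ is an isomorphism from $c$ onto a substructure of $j(c)$ that is closed under $j(\Sigma)$. Once $\lambda$ has been made countable, the existence of such an isomorphism is the ill-foundedness of a tree. Hence $M$ satisfies that $\Col(\omega,\lambda)$ adds one. By \L o\'s's theorem, the corresponding statement about $c_d$, $c$ and $\Sigma$ holds in $L[\Sigma,c,c_d]$ for almost every $d$. Generics for $\Col(\omega,\eta_d)$ over this model exist. So there is a countable $X\subseteq\lambda$, closed under $\Sigma$, with $c\res X\cong c_d$. If II enumerates $X$, then she defeats the strategy, by (\ref{sandwich}).
\end{proof}

Let $\tau$ be a winning strategy for II. Let $A'$ be the set of $x$ such that $x\in A(c^\alpha\res X)$ for some run consistent with $\tau$. Then $A'$ is $\kappa$-Suslin and $A'\subseteq A$.

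Conversely, let $x\in A_\alpha$. The ultraproduct $G$ of the sets $G_{x,d}$ witnesses $x\in A(c^\alpha)$. Let $X$ be a countable elementary substructure of $(c^\alpha,G)$ that is closed under the responses of $\tau$ after the first move $\alpha$. If I plays $\alpha$ and enumerates $X$, then the run produces exactly $X$, and $G\cap X$ witnesses $x\in A(c^\alpha\res X)$. So $A'=A$.
\end{proof}

\begin{theorem}[$\ZF$]\label{redundant}
Assume ordinal determinacy, and assume that every set of reals is $\infty$-Borel. Then $\DCR$ holds, and hence so does $\AD^+$.
\end{theorem}

\begin{proof}
Suppose that $P$ is a bad relation, defined by an infinitary formula $\psi\in L[S_0]$. Let $W=\HOD_{S_0}$. Let $\fB$ be the family of sets of reals defined by formulas in $W$ of hereditary size less than $\kappa$ in $W$. This family is canonically well-ordered. For each of its members we can canonically choose a bounded $S\subseteq\kappa$ such that $L[S]$ contains a defining formula. By Theorem \ref{structure}(a), $\fB\subseteq\Delta$, and so $P\notin\fB$.

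\begin{claim}\label{unbounded}
The ordinals $\Theta_B$, for $B\in\fB$, are cofinal in $\kappa$.
\end{claim}

\begin{proof}[Proof of Claim \ref{unbounded}]
In $L[S_0]$, well-order the subformulas of $\psi$ so that each comes after its own subformulas. Let $\langle B_\xi:\xi<\zeta\rangle$ list the distinct sets that they define, in order of first appearance. Each $B_\xi$ is defined by an atom, or is the complement of an earlier set, or is a union of earlier sets. By recursion we obtain in $W$ a formula for $B_\xi$ of hereditary size at most $|\xi|+\omega$. So $B_\xi\in\fB$ whenever $\xi<\kappa$. Since $P$ is on the list, $\zeta>\kappa$. Thus $\fB$ contains $\kappa$ distinct sets. By Lemma \ref{bound}, no $E\in\Delta$ is a Wadge upper bound for $\fB$, and the claim follows.
\end{proof}

\noindent{\sc Case 1:} {\sl $\kappa$ is singular.} Let $\delta=\cf(\kappa)$, and choose $B_i\in\fB$ for $i<\delta$ with the $\Theta_{B_i}$ cofinal in $\kappa$. By Theorem \ref{structure}(a), there is a tree $T$ on some $\omega\times\lambda$ with $\lambda<\kappa$ whose projection is not $\delta$-Suslin. So for some $s$, the set $T(s)$ has at least $\delta$ elements. Let $u_i$, for $i<\delta$, be the first $\delta$ of them, and put
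\[C_i=\{x\in p[T]:s\subseteq x\text{ and }u_i\subseteq f_x\}.\]
These sets are nonempty and pairwise disjoint. Each of them, and also their union $C$, is defined by an infinitary formula in $L[T]$. Let $E=\bigcup_{i<\delta}C_i\times B_i$. Then
\[\lnot E=(\lnot C\times\R)\cup\bigcup_{i<\delta}(C_i\times\lnot B_i).\]
By Lemma \ref{unions}, $E$ and $\lnot E$ are $\kappa$-Suslin. So $E\in\Delta$ by Theorem \ref{structure}(e), and $\Theta_E<\kappa$. But every $B_i$ is $\le_WE$, a contradiction.

\smallskip
\noindent{\sc Case 2:} {\sl $\kappa$ is regular.} Then $\fB$ is closed under complements, and under unions of sequences of length less than $\kappa$ that are ordinal definable from $S_0$. It is not closed under all well-ordered unions that are ordinal definable from $S_0$, for then induction on subformulas would put $P$ in $\fB$. Take a counterexample, discard the terms that add nothing new, and form the partial unions. This gives a strictly increasing sequence $\langle A_\alpha:\alpha<\kappa\rangle$ in $\fB$, with each $A_{<\alpha}=\bigcup_{\beta<\alpha}A_\beta$ also in $\fB$.

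Let $\varphi(x)$ be the least $\alpha$ with $x\in A_\alpha$. Then
\[{\le^*}=\bigcup_{\alpha<\kappa}A_\alpha\times\lnot A_{<\alpha},\qquad{<^*}=\bigcup_{\alpha<\kappa}A_\alpha\times\lnot A_\alpha.\]
By Lemma \ref{unions}, $\varphi$ is a Suslin norm, and ${\le^*}=p[T]$ for a tree $T$ on $\omega\times\kappa$. Since $\le_\varphi$ has length $\kappa$, we have $p[T]\notin\Delta$ and $T\in L(\le_\varphi,\R)$.

For $\alpha<\kappa$, let $\mathcal{K}_\alpha$ be the set of codes $z$ for pairs $(Y,Z)$ such that $Y\subseteq\OR$, $Z\subseteq\sup Y$ and $Z\in L[T\res\alpha,Y]$. Membership of $z$ in $\mathcal{K}_\alpha$ is decided uniformly in $L[T\res\alpha,z]$. So Lemma \ref{unions} gives a tree projecting to $\bigcup_\alpha\mathcal{K}_\alpha$. This tree is thin, because for each $Y$ the sets $Z$ form a well-orderable family. Thus $T$ is tame, contradicting Lemma \ref{selfdual}.
\end{proof}

\section{An inner model of real determinacy}\label{secB}

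In this section we assume only $\ZF+\AD+\lnot\DCR$. For $E\in\Delta$, say that $U\subseteq\R$ is $\Sigma^2_1(E)$ \emph{over} $\Delta$ if
\[U=\{x:\exists B\in\Delta\ \psi(x,E,B)\},\]
where $\psi$ is a formula of second order arithmetic with predicates for $E$ and $B$. By a \emph{$\Delta$-model} we mean a model $L(B,\R)$ with $B\in\Delta$.

\begin{lemma}\label{sigma21}
Let $U$ be $\Sigma^2_1(E)$ over $\Delta$. Then there are a tree $T$ on $\omega\times\kappa$ and a set $E_0\in\Delta$ such that $p[T]=U$ and, for each $\alpha<\kappa$, the tree $T\res\alpha$ is ordinal definable from $E_0$ in some $\Delta$-model.
\end{lemma}

\begin{proof}
We first work in a $\Delta$-model, where $\DC$ holds. Let $\lambda<\Theta$, and let $j$ be the Martin ultrapower map. For $a\in j(\lambda)^n$, let $\nu(a)=\{X\subseteq\lambda^n:a\in j(X)\}$. A sequence of countably complete ultrafilters $\nu_n$ on $\lambda^n$ is a \emph{complete tower} if, whenever $X_n\in\nu_n$ for all $n$, there is a $t\in\lambda^\omega$ with $t\res n\in X_n$ for all $n$.

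\begin{claim}\label{towers}
$\langle\nu_n\rangle$ is a complete tower if and only if there is a $\gamma\in j(\lambda)^\omega$ with $\nu_n=\nu(\gamma\res n)$ for all $n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{towers}]
The condition is sufficient by the countable completeness of $\mu$. For necessity we use Kunen's argument. Code the subsets of $\lambda^{<\omega}$ by reals, and let $X^d_n$ be the intersection of the members of $\nu_n$ coded in $\R_d$. Let $t_d$ be the leftmost sequence with $t_d\res n\in X^d_n$ for all $n$, and put $\gamma(n)=[d\mapsto t_d(n)]$. Then $\nu_n\subseteq\nu(\gamma\res n)$, so these ultrafilters are equal.
\end{proof}

The same argument shows that every countably complete ultrafilter on $\lambda^n$ has the form $\nu(a)$. We may therefore identify these ultrafilters with ordinals. A \emph{system} $m$ on $\lambda$ assigns to each $s\in\omega^n$ such an ultrafilter on $\lambda^n$, and we regard $m$ as an $\omega$-sequence of ordinals. Let
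\[S_m=\{x:\langle m(x\res n):n\in\omega\rangle\text{ is a complete tower}\}.\]
Call a relation on systems and reals \emph{definably Suslin} if it is the projection of an ordinal definable tree. By Claim \ref{towers}, ``$x\in S_m$'' is definably Suslin. So is its negation, by the Martin--Solovay construction: a sequence is not a complete tower if and only if either some $\nu_{n+1}$ fails to project to $\nu_n$, or there are ordinals with $\beta_{n+1}<j_{n,n+1}(\beta_n)$ for all $n$, where $j_{n,n+1}$ is the natural map between the ultrapowers.

The definably Suslin relations are closed under $\land$, $\lor$ and $\exists^\R$. They are also closed under $\forall^\R$, by the proof of the second periodicity theorem \cite[6C]{Mosch} applied to the leftmost branch scale. Indeed, the comparison games of that proof play only the quantified reals, and the other arguments need only converge coordinatewise. Hence $\psi(x,S_{m_0},S_m)$ is a definably Suslin relation of $x$, $m_0$ and $m$.

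We now return to $V$. By Lemma \ref{joins} and Theorem \ref{quoted}(d), every set in $\Delta$ is $S_m$ for some system $m$ in some $\Delta$-model. By the coding lemma, larger $\Delta$-models compute $S_m$ in the same way. Choose $E_0\in\Delta$ so that $E=S_{m_0}$ for a system $m_0$ that is ordinal definable from $E_0$ in $L(E_0,\R)$. For each $\Delta$-model $M$ containing $E_0$, put
\[U^M=\{x:\psi(x,E,S_m)\text{ for some system }m\in M\text{ on an ordinal below }\Theta^M\}.\]
Then $U=\bigcup_MU^M$, by Theorem \ref{structure}(a). In $M$, the set $U^M$ is the projection of a tree that is ordinal definable from $E_0$. Restricting to leftmost branches, we may take this tree to be on an ordinal below $\Theta^M$. Let $T^M$ be the least such tree.

Let $T$ be the disjoint union of the $T^M$, where the branches of $T^M$ are marked by the first ordinal coordinate $\Theta^M$. Then $p[T]=U$. The tree $T\res\alpha$ involves only the models with $\Theta^M<\alpha$, so it is ordinal definable from $E_0$ in every sufficiently large $\Delta$-model.
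\end{proof}

For $E\in\Delta$ and bounded $Y,Z\subseteq\omega_1$, write $Z\in O(E,Y)$ if $Z$ is ordinal definable from $E$ and $Y$ in some $\Delta$-model containing $E$. The $\Delta$-models are well-ordered, so $O(E,Y)$ contains only countably many subsets of each countable ordinal.

In the codes, the relation $Z\in O(E,Y)$ is $\Sigma^2_1(E)$ over $\Delta$. Indeed, it holds if and only if some set in $\Delta$ codes a limit level $L_\xi(B,\R)$ over which $Z$ is definable from $E$, $Y$ and ordinals. One direction follows by reflection and by collapsing a hull that contains $\R$. For the other, $L_\xi(B,\R)$ is definable from $\xi$ and the Wadge rank of $B$.

\begin{lemma}\label{inDelta}
If $E\in\Delta$ and $U$ is $\Sigma^2_1(E)$ over $\Delta$, then $U\in\Delta$.
\end{lemma}

\begin{proof}
Suppose not, and let $T$ and $E_0$ be as in Lemma \ref{sigma21}. By Lemma \ref{selfdual}, it suffices to show that $T$ is tame. (T1) is Theorem \ref{structure}(c).

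For $x\in U$, let $\varphi(x)$ be the least Wadge rank of a $B\in\Delta$ with $\psi(x,E,B)$. Quantification over the sets of Wadge rank below, or at most, that of $B$ is projective in $B$. So $\le^*$ and $<^*$ are $\Sigma^2_1(E)$ over $\Delta$, and $\varphi$ is a Suslin norm by Lemma \ref{sigma21}. By Theorem \ref{structure}(d), $T\in L(U,\R)\subseteq L(\le_\varphi,\R)$. This gives (T2).

Finally, the codes for pairs $(Y,Z)$ with $Z\subseteq\sup Y$ and $Z\in O(E_0,Y)$ form a Suslin set, by Lemma \ref{sigma21}. Any tree for this set is thin and witnesses (T3).
\end{proof}

\begin{theorem}[$\ZF+\AD$]\label{lowerbound}
If $\DCR$ fails, then there is an inner model of $\ZF+\ADR$ containing all the reals.
\end{theorem}

\begin{proof}
Let $E\in\Delta$, and regard reals as subsets of $\omega$. By Lemmas \ref{inDelta} and \ref{selfdual}, the total relation $y\notin O(E,x)$ is in $\Delta$. So it has a uniformizing function $F\in\Delta$. In no $\Delta$-model is $F$ ordinal definable from $E$ and a real $x$, since then $F(x)\in O(E,x)$. By Wadge's lemma, every set of reals that is ordinal definable from $E$ and a real in some $\Delta$-model is $\le_WF$.

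The Wadge ranks of the sets in $\Delta$ are the ordinals below $\kappa$. By the preceding paragraph and Theorem \ref{structure}(b), for each $\beta<\kappa$ there is a least $\beta'\in(\beta,\kappa)$ such that, for every $E$ of Wadge rank at most $\beta$,
\begin{enumerate}
\item every set of reals that is ordinal definable from $E$ and a real in some $\Delta$-model has Wadge rank less than $\beta'$, and
\item $E$ is Suslin in $L(B,\R)$ for some $B$ of Wadge rank less than $\beta'$.
\end{enumerate}
Let $\gamma$ be the supremum of $0,0',0'',\dots$. By Theorem \ref{structure}(c), $\gamma<\kappa$. Let $\Delta_0$ be the collection of sets of Wadge rank less than $\gamma$, and let $M=L(\Delta_0,\R)$.

The model $M$ is definable from $\gamma$ in every sufficiently large $\Delta$-model. Each set of reals in $M$ is therefore ordinal definable there from a member of $\Delta_0$ and a real. By (1), $\pow(\R)\cap M=\Delta_0$. By (2), $M$ satisfies that every set of reals is Suslin. It also satisfies $\AD+\DCR$, since it is contained in a $\Delta$-model. By the theorem of Martin and Woodin, these three statements imply $\ADR$ (see \cite{Larson}).
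\end{proof}

\subsubsection*{A final note}
We have not shown that $\AD$ alone implies $\DCR$. By Theorem \ref{structure}, in a counterexample the sets that are Suslin in models of $\DC$ form a selfdual class $\Delta$ whose height $\kappa<\Theta$ has uncountable cofinality. The only use of the additional hypotheses in Theorem \ref{redundant} was to build trees on $\kappa$ from the sets below it. Building such trees from $\AD$ alone is also the obstacle in the problem of whether $\AD+\DCR$ implies $\AD^+$.

\begin{thebibliography}{99}

\bibitem{Buk} L. Bukovsk\'y, \emph{Characterization of generic extensions of models of set theory}, Fund. Math. \textbf{83} (1973), 35--46.

\bibitem{Crcm} D. W. Cunningham, \emph{The real core model and its scales}, Ann. Pure Appl. Logic \textbf{72} (1995), 213--289.

\bibitem{Cnot} D. W. Cunningham, \emph{Is there a set of reals not in $K(\R)$?}, Ann. Pure Appl. Logic \textbf{92} (1998), 161--210.

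\bibitem{PartI} D. W. Cunningham, \emph{Scales and the fine structure of $K(\R)$. Part I: Acceptability above the reals}, arXiv:math/0605445.

\bibitem{Jackson} S. Jackson, \emph{Structural consequences of AD}, Handbook of Set Theory, Springer, 2010, 1753--1876.

\bibitem{K81} A. S. Kechris, \emph{Souslin cardinals, $\kappa$-Souslin sets and the scale property in the hyperprojective hierarchy}, Cabal Seminar 77--79, Lecture Notes in Math. 839, Springer, 1981, 127--146.

\bibitem{K84} A. S. Kechris, \emph{The axiom of determinacy implies dependent choices in $L(\R)$}, J. Symbolic Logic \textbf{49} (1984), 161--173.

\bibitem{Larson} P. B. Larson, \emph{Extensions of the Axiom of Determinacy}, University Lecture Series 78, Amer. Math. Soc., 2023.

\bibitem{MS83} D. A. Martin and J. R. Steel, \emph{The extent of scales in $L(\R)$}, Cabal Seminar 79--81, Lecture Notes in Math. 1019, Springer, 1983, 86--96.

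\bibitem{MS08} D. A. Martin and J. R. Steel, \emph{The tree of a Moschovakis scale is homogeneous}, Games, Scales, and Suslin Cardinals: The Cabal Seminar, Vol. I, Cambridge Univ. Press, 2008.

\bibitem{MW} D. A. Martin and W. H. Woodin, \emph{Weakly homogeneous trees}, Games, Scales, and Suslin Cardinals: The Cabal Seminar, Vol. I, Cambridge Univ. Press, 2008.

\bibitem{Mosch} Y. N. Moschovakis, \emph{Descriptive Set Theory}, 2nd ed., Amer. Math. Soc., 2009.

\bibitem{Muller} S. M\"uller, \emph{The axiom of determinacy implies dependent choice in mice}, Math. Log. Q. \textbf{65} (2019), 370--375; arXiv:1907.02755.

\bibitem{MWc} S. M\"uller and B. Wcis{\l}o, \emph{A model with fragments of projective determinacy and failures of DC}, arXiv:2505.16628.

\bibitem{Steel} J. R. Steel, \emph{The derived model theorem}, Logic Colloquium 2006, Cambridge Univ. Press, 2009.

\bibitem{ST} J. R. Steel and N. Trang, \emph{$\AD^+$, derived models, and $\Sigma_1$-reflection}, unpublished notes.

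\bibitem{Wilson} T. M. Wilson, \emph{Contributions to descriptive inner model theory}, Ph.D. thesis, University of California, Berkeley, 2012.

\bibitem{Woodin} W. H. Woodin, \emph{The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal}, 2nd ed., de Gruyter, 2010.

\end{thebibliography}

\end{document}
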